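\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Glie}{\mathfrak{g}}
\newcommand{\Tlie}{\mathfrak{t}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conjecture}{Conjecture}

\title{Twisted fusion products and extended $QQ$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove for every simple Lie algebra the conjecture of Frenkel and Hernandez which identifies the $Q$-variables with $q$--characters of simple modules of shifted quantum affine algebras. It was known in simply-laced types and in rank two. More generally, we show that the Weyl group symmetry of $q$--characters sends each simple finite-dimensional module of a shifted algebra to a simple module in the category $\mathcal{O}$. The modules are extracted from fusion products, defined by the Drinfeld coproduct and twisted by Lusztig automorphisms. As applications we obtain the extended $QQ$-system, the extended Baxter relations and a character formula in all types.
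\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Glie$ be a simple Lie algebra with Weyl group $W$, and let $\U^\mu$ be the shifted quantum affine algebra attached to a coweight $\mu$ \cite{FT}. The simple objects $L(f)$ of its category $\mathcal{O}$ are labelled by tuples $f$ of rational functions \cite{H}. Basic examples are the one-dimensional prefundamental modules $L(\Psi_{i,a})$. They play the role of Baxter's $Q$-operators, and they occur in the Baxter relations and in the $Q\widetilde{Q}$-system (see \cite{FH1, FH2, H, HJ}).

Frenkel and Hernandez found that $q$--characters are invariant under operators $\Theta_w$ ($w \in W$) \cite{FH3}. Applied to $\Psi_{i,a}$, these operators produce series $\Q_{w\omega_i,a}$, the $Q$-variables, with leading monomials $\Psi_{w\omega_i,a}$. The $Q$-variables solve a system of quadratic relations, the extended $QQ$-system, and they form the initial seeds of the cluster algebras of \cite{GHL1, GHL2}. Their definition involves inverses of power series, so that even the positivity of their coefficients is not apparent. The following interpretation is proposed in \cite{FH4}.

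\begin{conjecture}[\cite{FH4}; see also {\cite[Conjecture 11.14]{GHL2}}]
For all $w \in W$, all nodes $i$ and all $a \in \CC^{\ast}$,
$$\chi_q\big(L(\Psi_{w\omega_i,a})\big) = \Q_{w\omega_i,a}.$$
\end{conjecture}

\noindent Simple reflections and the Lie algebras of rank two are treated in \cite{FH2, FH4}. The simply-laced types were settled recently by Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes, by means of truncated shifted Yangians \cite{KLLPW} (see \cite[Remark 11.15]{GHL2}). To our knowledge the conjecture has remained open in types $B_n$, $C_n$ ($n \geq 3$) and $F_4$.

\medskip

This article has two purposes. The first is to prove the conjecture for all $\Glie$, by a uniform argument. The second is to show that it is a special case of a general property: \emph{$\Theta_w$ sends the $q$--character of any simple finite-dimensional $\U^\mu$-module to the $q$--character of a simple $\U^{w\mu}$-module in the category $\mathcal{O}$.} The conjecture is the case of the modules $L(\Psi_{i,a})$.

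\medskip

Here is the method. Mansuy \cite{Ma} obtains modules generated by an extremal vector from the fusion product of an $\ell$-highest weight module and an $\ell$-lowest weight module, the action being given by the Drinfeld coproduct. We use this idea in the opposite direction. We first produce a simple module whose generating vector sits at the vertex of a $w$-twisted cone of weights. We then recover the $\ell$-highest weight module that we want as one of its two factors.

More precisely, the Weyl group does not act on a given shifted algebra, but the Lusztig automorphisms act on the quantum loop algebra. So we fuse our module with an auxiliary module of opposite shift and generic spectral parameters, and we twist the result by $w$. For a Zariski dense set of other values of the parameters, the simple module with the same $\ell$-lowest weight is finite-dimensional, and the twist does not change it. This determines the twisted $q$--character. Finally the two factors have disjoint spectral supports, which allows us to separate them again.

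Several ingredients come from earlier work. Twists of the category $\mathcal{O}$ by Lusztig automorphisms were introduced for Borel algebras by Wang \cite{W}, who proposed a connection with shifted algebras. Interpolation between finite-dimensional modules goes back to \cite{HJ, MY}. The decomposition of the currents according to their supports is used in \cite{MY, Y}, and the rationality of the Drinfeld coproduct in \cite{GTL, H}.

\medskip

The text is arranged as follows.

Section 2 gathers the definitions of the shifted algebras, of their representations and of the operators $\Theta_w$. In Section 3 we show that a fusion product of simple $\ell$-lowest weight modules with disjoint supports is simple (Proposition \ref{fusion}), and we prove a converse statement which extracts a factor (Proposition \ref{extract}). In Section 4 we compute the $q$--character of a twisted fusion product (Proposition \ref{twist}) and deduce the main result (Theorem \ref{main}). Section 5 contains the proof of the conjecture (Theorem \ref{thmQ}) and its consequences (Corollary \ref{cor}).

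\section{Background}

\subsection{Cartan matrix}
Let $I$ be the set of nodes of $\Glie$. We denote by $\alpha_i$, $\alpha_i^\vee$, $\omega_i$, $\omega_i^\vee$ the simple roots, simple coroots, fundamental weights and fundamental coweights, by $Q$ the root lattice and by $Q^+$ its positive cone. Set $C_{ij} = \alpha_j(\alpha_i^\vee)$ and $B_{ij} = r_i C_{ij} = (\alpha_i, \alpha_j)$, where the $r_i$ are coprime positive integers. We fix $q \in \CC^{\ast}$, not a root of unity, and put $q_i = q^{r_i}$.

The Weyl group acts on the torus $\Tlie = \mathrm{Hom}(Q, \CC^{\ast})$, which we identify with $(\CC^{\ast})^I$ by $\gamma \mapsto (\gamma(\alpha_i))_i$. A weight $\lambda$ defines $[\lambda] \in \Tlie$ by $[\lambda](\alpha) = q^{(\lambda, \alpha)}$.

For $w \in W$, let $\Delta_w$ be the set of positive roots $\beta$ such that $w^{-1}\beta < 0$, and let $Q_w$ be its $\NN$-span. Then $-Q_w \subset wQ^+ \cap (-Q^+)$. If $\ell(s_jw) > \ell(w)$, then $\Delta_{s_jw} = s_j\Delta_w \sqcup \{\alpha_j\}$.

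\subsection{Shifted quantum affine algebras}

\begin{defi}\cite{FT}
For a coweight $\mu$, the algebra $\U^\mu$ is generated by the coefficients of the series $(i \in I)$
$$x_i^\pm(z) = \sum_{r \in \ZZ} x_{i,r}^\pm z^r, \qquad \phi_i^+(z) = \sum_{m \geq 0} \phi^+_{i,m} z^m, \qquad \phi_i^-(z) = \sum_{m \leq \alpha_i(\mu)} \phi^-_{i,m} z^m,$$
and by the inverses of $\phi^+_{i,0}$ and $\phi^-_{i,\alpha_i(\mu)}$. The $\phi^\pm_{i,m}$ commute with each other, and for $\epsilon \in \{+,-\}$
\begin{equation}\label{relphi}
(y - q^{\pm B_{ij}}z)\, \phi_i^\epsilon(z) x_j^\pm(y) = (q^{\pm B_{ij}}y - z)\, x_j^\pm(y) \phi_i^\epsilon(z),
\end{equation}
\begin{equation}\label{relcom}
[x_i^+(z), x_j^-(y)] = \frac{\delta_{ij}}{q_i - q_i^{-1}}\, \delta(z/y) \big(\phi_i^+(z) - \phi_i^-(z)\big),
\end{equation}
\begin{equation}\label{relxx}
(y - q^{\pm B_{ij}}z)\, x_i^\pm(z) x_j^\pm(y) = (q^{\pm B_{ij}}y - z)\, x_j^\pm(y) x_i^\pm(z),
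\end{equation}
\begin{equation}\label{relserre}
\mathop{\mathrm{Sym}}_{z_1, \dots, z_n} \sum_{k=0}^n (-1)^k \begin{bmatrix} n \\ k \end{bmatrix}_{q_i} x_i^\pm(z_1) \cdots x_i^\pm(z_k)\, x_j^\pm(y)\, x_i^\pm(z_{k+1}) \cdots x_i^\pm(z_n) = 0.
\end{equation}
Here $\delta(z) = \sum_{r \in \ZZ} z^r$, and in \eqref{relserre} we have $i \neq j$ and $n = 1 - C_{ij}$.
\end{defi}

The quantum loop algebra $\U$ is the quotient of $\U^0$ in which the central elements $\phi^+_{i,0}\phi^-_{i,0}$ are equal to $1$.

\subsection{Representations of $\U^\mu$}
We call a $\U^\mu$-module $M$ \emph{admissible} if $M = \bigoplus_{\gamma \in \Tlie} M_\gamma$, where $M_\gamma$ is finite-dimensional and $\phi^+_{i,0}$ acts on it by $\gamma(\alpha_i)$. It is in the category $\mathcal{O}$ if moreover its weights lie in finitely many cones $\gamma[-Q^+]$.

\begin{lem}\label{rational}
On each weight space of an admissible module, $x_j^\pm(z)$ is annihilated by a non-zero polynomial in $z$. The series $\phi_j^+(z)$ and $\phi_j^-(z)$ are the expansions at $0$ and at $\infty$ of one rational function $\phi_j(z)$.
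\end{lem}

\begin{proof}
By \eqref{relphi}, the commutator with $\phi^+_{j,1}(\phi^+_{j,0})^{-1}$ multiplies $x_j^\pm(z)$ by a non-zero multiple of $z^{-1}$. This commutator is an endomorphism of the finite-dimensional space $\mathrm{Hom}(M_\gamma, M_{\gamma[\pm\alpha_j]})$, whence the first claim. By \eqref{relcom}, we get $p\phi_j^+ = p\phi_j^-$ for some non-zero polynomial $p$, and both sides must then be polynomials.
\end{proof}

Let $\M$ be the multiplicative group of $I$-tuples $f = (f_i(z))$ of rational functions which are regular and non-zero at $0$. We set
$$\wt(f) = f(0) \in \Tlie, \qquad \deg f = \sum_i \deg(f_i)\, \omega_i^\vee.$$
The group $\M$ is the product of $\Tlie$ and of the free abelian group on the $\Psi_{i,a}$ ($i \in I$, $a \in \CC^{\ast}$), where $\Psi_{i,a}$ has entry $1 - az$ at $i$ and $1$ elsewhere. An admissible module is the direct sum of the generalized eigenspaces $M_f$ ($f \in \M$) of the $\phi_i(z)$. Its $q$--character is $\chi_q(M) = \sum_f \dim(M_f)\, f$.

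\begin{thm}\cite{H}
For $f \in \M$, the simple $\U^{\deg f}$-module $L(f)$ of $\ell$-highest weight $f$ is admissible. Every simple module in the category $\mathcal{O}$ is of this form.
\end{thm}

Exchanging $x_i^+(z)$ with $x_i^-(z)$ and fixing $\phi_i^\pm(z)$ gives an isomorphism between the algebras $\U^\mu$ for $q$ and for $q^{-1}$. Hence there is also a simple admissible module $L^-(f)$ of $\ell$-lowest weight $f$, with weights in $\wt(f)[Q^+]$. Every simple finite-dimensional $\U^\mu$-module is of this form. If $f$ is polynomial, then $L^-(f) = L(f)$ has dimension one. Rescaling the generators shows that multiplying $f$ by an element of $\Tlie$, or replacing $f(z)$ by $f(bz)$, has the same effect on every term of $\chi_q(L^-(f))$.

We will use the elements
$$Y_{i,a} = [\omega_i] \frac{\Psi_{i,aq_i^{-1}}}{\Psi_{i,aq_i}}, \qquad \Pi_{j,a} = \prod_{i \neq j} \prod_{s=0}^{-C_{ji}-1} \Psi_{i,aq_j^{C_{ji}+1+2s}},$$
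\begin{equation}\label{defA}
A_{j,a} = [\alpha_j] \prod_{i \in I} \frac{\Psi_{i,aq^{-B_{ij}}}}{\Psi_{i,aq^{B_{ij}}}} = [\alpha_j]\, \frac{\Psi_{j,aq_j^{-2}}\, \Pi_{j,aq_j}}{\Psi_{j,aq_j^{2}}\, \Pi_{j,aq_j^{-1}}}.
\end{equation}
Recall that $A_{j,a}$ is the product of $Y_{j,aq_j^{-1}}Y_{j,aq_j}$ and of a Laurent monomial in the $Y_{i,b}$ with $i \neq j$ and $b \in aq^\ZZ$.

\begin{thm}\label{findim}
\begin{enumerate}
\item[(i)] \cite{CP} If $f$ is a product of elements $Y_{i,a}^{-1}$, then $L^-(f)$ is a finite-dimensional $\U$-module of type $1$.
\item[(ii)] \cite{FR, FM} For each $j \in I$, the $q$--character of a finite-dimensional $\U$-module of type $1$ is a polynomial in the $Y_{i,a}^{\pm 1}$ $(i \neq j)$ and the $Y_{j,a}(1 + A_{j,aq_j}^{-1})$.
\end{enumerate}
\end{thm}

Let $X \subset \CC^{\ast}$ be stable under multiplication by $q^{\pm 1}$, and let $X'$ be its complement. We say that $f \in \M$ is \emph{supported on $X$} if it belongs to the group generated by $\Tlie$ and the $\Psi_{i,a}$ with $a \in X$. Let $\A_X$ be the group generated by the $A_{j,c}$ with $c \in X$. We have
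\begin{equation}\label{disjoint}
\A_X \cap \A_{X'} = \{1\}.
\end{equation}
Indeed an element of the intersection is a constant $[\beta]$ with $\beta \in Q$. Every monomial $f$ in the $A_{j,c}^{\pm 1}$ satisfies $f(0)f(\infty) = 1$, so $\beta = 0$.

\subsection{Lusztig automorphisms}
The algebra $\U$ is the level zero quotient of the Drinfeld--Jimbo quantum affine algebra \cite{Be}. So each $w \in W$ gives a Lusztig automorphism $\mathsf{T}_w$ of $\U$ \cite{L}. For a $\U$-module $M$, let $M^w$ be its pull-back by $\mathsf{T}_w^{-1}$. We need only two standard facts \cite[Chapter 37]{L}.
\begin{itemize}
\item[-] If $M$ is admissible, so is $M^w$, and $(M^w)_{w\gamma} = M_\gamma$.
\item[-] If $V$ is finite-dimensional of type $1$, then $V^w \simeq V$.
\end{itemize}

\subsection{The operators $\Theta_w$}
These operators are due to Frenkel and Hernandez \cite{FH3, FH4}. We describe them in the form that we need.

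For $u \in W$, let $\Y_u$ be the ring of formal sums $\sum_{f \in \M} c_f f$ ($c_f \in \ZZ$) whose terms have weights in finitely many cones $\gamma[uQ^+]$, with finitely many terms of each weight. Thus $\chi_q(L^-(f)) \in \Y_e$. Set
$$\Sigma_{j,a} = \sum_{k \geq 0} \big(A_{j,a} A_{j,aq_j^{-2}} \cdots A_{j,aq_j^{-2(k-1)}}\big)^{-1} = 1 + A_{j,a}^{-1} \Sigma_{j,aq_j^{-2}}.$$
Define multiplicative maps $T_j$ and $\Theta_j$ on $\M$ as follows. Both act on $\Tlie$ by $s_j$, both fix the $\Psi_{i,a}$ with $i \neq j$, and
$$T_j(\Psi_{j,a}) = \Pi_{j,aq_j^{-1}} \Psi_{j,aq_j^{-2}}^{-1}, \qquad \Theta_j(\Psi_{j,a}) = T_j(\Psi_{j,a})\, \Sigma_{j,aq_j^{-2}}.$$
The $T_j$ satisfy the braid relations \cite{C, FH4}, and so they define automorphisms $T_w$ of $\M$. We have $\wt(T_wf) = w\,\wt(f)$ and $\deg(T_wf) = w \deg f$.

The series $\Theta_j(f)$ is $T_j(f)$ times a series in the $A_{j,c}^{-1}$ with constant term $1$. If $\ell(s_ju) > \ell(u)$, then $-\alpha_j$ belongs to the cone $s_juQ^+$. In this case termwise substitution converges, and defines a ring morphism $\Theta_j : \Y_u \to \Y_{s_ju}$. Composing along a reduced expression of $w$, we obtain ring morphisms
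$$\Theta_w : \Y_u \longrightarrow \Y_{wu} \qquad \text{whenever } \ell(wu) = \ell(w) + \ell(u).$$
The series $\Theta_w(f)$ does not depend on $u$, and $\Theta_w$ commutes with the substitutions $z \mapsto bz$. Everything in Sections 3 and 4 holds for any choice of the reduced expression.

\begin{lem}\label{theta}
Let $f \in \M$ and $w \in W$.
\begin{enumerate}
\item[(i)] The terms of $\Theta_w(f) - T_w(f)$ have weights $w(\wt f)[-\beta]$ with $\beta \in Q_w \setminus \{0\}$.
\item[(ii)] If $f$ is supported on $X$, so is $T_w(f)$, and the terms of $\Theta_w(f)$ lie in $T_w(f)\A_X$. Moreover $T_w(\A_X) \subset \A_X$.
\item[(iii)] \cite{FH3} If $V$ is a finite-dimensional $\U$-module of type $1$, then $\Theta_w(\chi_q(V)) = \chi_q(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Point (i) follows by induction from $\Delta_{s_jw} = s_j\Delta_w \sqcup \{\alpha_j\}$. By \eqref{defA}, we have $T_j(Y_{j,a}) = Y_{j,a}A_{j,aq_j^{-1}}^{-1}$, while the $Y_{i,a}$ with $i \neq j$ are fixed by $T_j$ and $\Theta_j$. Hence $T_j(\A_X) \subset \A_X$, and (ii) follows by induction. Finally
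$$\Theta_j(Y_{j,a}) = Y_{j,a} \frac{\Sigma_{j,aq_j^{-1}} - 1}{\Sigma_{j,aq_j^{-1}}}, \qquad \Theta_j(Y_{j,a}A_{j,aq_j}^{-1}) = Y_{j,a} \frac{\Sigma_{j,aq_j}}{\Sigma_{j,aq_j^{-1}}}.$$
The sum of these two series is $Y_{j,a}(1 + A_{j,aq_j}^{-1})$. So (iii) follows from Theorem \ref{findim}(ii).
\end{proof}

\subsection{Drinfeld coproduct}
For an indeterminate $t$, the formulas
\begin{equation}\label{coprod}
\begin{aligned}
\Delta_t(x_i^+(z)) &= x_i^+(z) \otimes 1 + \phi_i^-(z) \otimes x_i^+(tz),\\
\Delta_t(x_i^-(z)) &= x_i^-(z) \otimes \phi_i^+(tz) + 1 \otimes x_i^-(tz),\\
\Delta_t(\phi_i^\pm(z)) &= \phi_i^\pm(z) \otimes \phi_i^\pm(tz)
\end{aligned}
\end{equation}
define an algebra morphism $\U^{\mu+\nu} \to (\U^\mu \otimes \U^\nu)((t))$ (see \cite[Section 10]{FT} and \cite[Section 5]{H}). When the resulting action on a tensor product is rational in $t$ and regular at $t = 1$, we call its specialization the fusion product.

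\section{Fusion product of modules with disjoint supports}

In this section $X$ and $X'$ are complementary subsets of $\CC^{\ast}$, stable under $q^{\pm 1}$. The first part decomposes the currents according to their supports. The second part builds a simple module from two factors, supported on $X$ and on $X'$. The third part goes in the other direction.

\subsection{Local components of the currents}
Let $M$ be admissible. By Lemma \ref{rational}, there is on each weight space a unique finite decomposition
$$x_j^\pm(z) = \sum_{c \in \CC^{\ast}} x_{j,c}^\pm(z), \qquad (1 - cz)^n\, x_{j,c}^\pm(z) = 0 \text{ for } n \gg 0.$$
Each component is a polynomial multiple of $x_j^\pm(z)$, so submodules are stable under its coefficients. We can multiply $x_{j,c}^\pm(z)$ by any rational function regular at $c^{-1}$, by using a Taylor polynomial. We write $x_{j,X}^\pm(z) = \sum_{c \in X} x_{j,c}^\pm(z)$.

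Similarly, let $R$ be a rational function regular at $0$. The difference $D(R)$ of its expansions at $0$ and at $\infty$ is a finite sum $\sum_c D_c(R)$. The component $D_c(R)$ vanishes if and only if $R$ is regular at $c^{-1}$. If $g$ is regular at $0$ and at $c^{-1}$, then $D_c(gR) = gD_c(R)$.

The relations \eqref{relphi}--\eqref{relserre} can be decomposed in this way in each of the variables of the currents $x_j^\pm$. From \eqref{relcom} and \eqref{relphi} we get
\begin{equation}\label{loccom}
[x_{i,c}^+(z), x_{j,c'}^-(y)] = \frac{\delta_{ij}\,\delta_{cc'}}{q_i - q_i^{-1}}\, \delta(z/y)\, D_c(\phi_i)(z),
\end{equation}
\begin{equation}\label{locphi}
\phi_i(z)\, x_{j,c}^\pm(y) = \Big(\frac{q^{B_{ij}}y - z}{y - q^{B_{ij}}z}\Big)^{\pm 1} x_{j,c}^\pm(y)\, \phi_i(z).
\end{equation}
In \eqref{locphi} the fraction is expanded at $y = c^{-1}$, where its value is the $i$-th entry of $A_{j,c}$. Hence the coefficients of $x_{j,c}^\pm(y)$ send $M_f$ to $M_{fA_{j,c}^{\pm 1}}$.

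\begin{lem}\label{exchange}
Let $c \in X$, $c' \in X'$ and $\epsilon, \epsilon' \in \{+,-\}$. On each weight space, the coefficients of $x_{i,c}^\epsilon(z) x_{j,c'}^{\epsilon'}(y)$ and those of $x_{j,c'}^{\epsilon'}(y) x_{i,c}^\epsilon(z)$ span the same space of operators.
\end{lem}

\begin{proof}
If $\epsilon \neq \epsilon'$, the two currents commute by \eqref{loccom}. If $\epsilon = \epsilon'$, take the $(c,c')$-component of \eqref{relxx}. Since $c/c' \notin q^\ZZ$, both linear factors are invertible modulo $(1-cz)^n$ and $(1-c'y)^n$. So each product is a polynomial multiple of the other.
\end{proof}

\begin{lem}\label{support}
Let $f$ be supported on $X$. Then the $\ell$-weights of $L^-(f)$ lie in $f\A_X$. For $c \in X'$, the currents $x_{j,c}^\pm(z)$ vanish on $L^-(f)$, and $\phi_j(z)$ is regular at $c^{-1}$.
\end{lem}

\begin{proof}
Let $v$ be an $\ell$-lowest weight vector and let $c \in X'$. As $D_c(f_j) = 0$, relation \eqref{loccom} shows that the coefficients of $x_{j,c}^+(z)v$ are annihilated by all the $x_{i,r}^-$. They are therefore zero, because $L^-(f)$ is simple.

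The module is spanned by words in the coefficients of the $x_{j,c}^+(z)$ ($c \in \CC^{\ast}$) applied to $v$. By Lemma \ref{exchange}, we can let the letters with $c \in X'$ act first. So only words with all $c \in X$ are needed, which proves the first claim. The vanishing of $x_{j,c}^\pm(z)$ for $c \in X'$ follows from \eqref{disjoint}, and the regularity of $\phi_j(z)$ from \eqref{loccom}.
\end{proof}

\subsection{Fusion product of $\ell$-lowest weight modules}

\begin{prop}\label{fusion}
Let $f$ be supported on $X$ and $g$ on $X'$. The fusion product of $L^-(f)$ and $L^-(g)$ is well-defined and isomorphic to $L^-(fg)$. In particular
$$\chi_q(L^-(fg)) = \chi_q(L^-(f))\, \chi_q(L^-(g)).$$
\end{prop}

\begin{proof}
Set $N = L^-(f)$ and $N' = L^-(g)$, with $\ell$-lowest weight vectors $v$ and $v'$. On a tensor product of weight spaces, the series in $t$ given by $\phi_i^-(z) \otimes x_{i,c}^+(tz)$ is the expansion of $\phi_i(z) \otimes x_{i,c}^+(tz)$, where $\phi_i$ is replaced by a Taylor polynomial at $z = (ct)^{-1}$. It is rational in $t$, and it is regular at $t = 1$ by Lemma \ref{support}. The same holds for the term $x_i^-(z) \otimes \phi_i^+(tz)$. So \eqref{coprod} specializes to an action on $N \otimes N'$. This module is admissible, its $q$--character is the product of those of the factors, and the currents act by
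\begin{align*}
x_{i,X}^+(z) &= x_i^+(z) \otimes 1, & x_{i,X'}^+(z) &= \phi_i(z) \otimes x_i^+(z),\\
x_{i,X}^-(z) &= x_i^-(z) \otimes \phi_i(z), & x_{i,X'}^-(z) &= 1 \otimes x_i^-(z).
\end{align*}

Let $S$ be a non-zero submodule. As $N'$ is simple, a suitable word in the coefficients of the $1 \otimes x_i^-(z)$ sends a given non-zero element of $S$ to a non-zero element of $N \otimes v'$. On $N \otimes v'$, the current $x_{i,X}^-(z)$ acts by $g_i(z)x_i^-(z) \otimes 1$, and $g_i$ is invertible at the points $c^{-1}$ with $c \in X$. As $N$ is simple, we get $v \otimes v' \in S$. In the same way the $x_{i,X'}^+(z)$ give $v \otimes N' \subset S$, and then the $x_{i,X}^+(z)$ give $S = N \otimes N'$. So the fusion product is simple, of $\ell$-lowest weight $fg$.
\end{proof}

\subsection{Extraction of a factor}
In the next statement, $M$ is not assumed to have a highest or a lowest weight.

\begin{prop}\label{extract}
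Let $M$ be a simple admissible $\U$-module. Let $f$ be supported on $X$ and $g$ on $X'$. Assume that $\chi_q(M) = FG$, where
\begin{itemize}
\item[-] the terms of $F$ lie in $f\A_X$, and $f$ has coefficient $1$ in $F$,
\item[-] the terms of $G$ lie in $g\A_{X'}$, and $g$ has coefficient $1$ in $G$.
\end{itemize}
Then $F$ is the $q$--character of a simple admissible $\U^{\deg f}$-module.
\end{prop}

\begin{proof}
Set $N = \bigoplus_{m \in \A_X} M_{fgm}$. By \eqref{disjoint}, $\dim M_{fgm}$ is the coefficient of $fm$ in $F$. In particular $M_{fg}$ is a line $\CC v$. Let $\mathfrak{A}$, $\mathfrak{A}'$ and $\mathfrak{H}$ be the unital algebras of operators on $M$ generated by the coefficients of the $x_{j,X}^\pm(z)$, of the $x_{j,X'}^\pm(z)$ and of the $\phi_j^\pm(z)$ respectively. The space $N$ is stable under $\mathfrak{A}$ and $\mathfrak{H}$.

\smallskip
\emph{Step 1: a non-zero subspace $S \subset N$ which is stable under $\mathfrak{A}$ and $\mathfrak{H}$ is equal to $N$.} For any $\mathfrak{H}$-stable subspace $S'$ of $M$, Lemma \ref{exchange} gives $\mathfrak{A}\mathfrak{A}'S' = \mathfrak{A}'\mathfrak{A}S'$. By \eqref{locphi}, this space is also $\mathfrak{H}$-stable, so it is a submodule.

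Taking $S' = S$, we find $M = \mathfrak{A}'S$. The space $S$ is the sum of its $\ell$-weight spaces, and $\mathfrak{A}'$ multiplies $\ell$-weights by elements of $\A_{X'}$. By \eqref{disjoint}, $S$ must contain a non-zero vector of $\ell$-weight $fg$, that is $v \in S$. Taking $S' = \CC v$, we find $M = \mathfrak{A}\mathfrak{A}'v$. By \eqref{disjoint} again, only the $\ell$-weight space $(\mathfrak{A}'v)_{fg} = \CC v$ contributes to $N$. Hence $N = \mathfrak{A}v \subset S$.

\smallskip
\emph{Step 2: on $N$, the function $\widetilde{\phi}_j(z) = g_j(z)^{-1}\phi_j(z)$ is regular at $c^{-1}$ for all $c \in X'$.} Let $S$ be the space of vectors $n \in N$ such that all the $\widetilde{\phi}_j(z)n$ have this property. It contains $v$, since $\widetilde{\phi}_j(z)v = f_j(z)v$, and it is stable under $\mathfrak{H}$. For $c \in X$, the Taylor coefficients at $y = c^{-1}$ of the fraction in \eqref{locphi} have their poles in $c^{-1}q^\ZZ$. So $S$ is stable under $\mathfrak{A}$, and $S = N$ by Step 1.

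\smallskip
\emph{Step 3: the action.} Let $\widetilde{\phi}_j^\pm(z)$ be the expansions of $\widetilde{\phi}_j(z)$ at $0$ and at $\infty$, and define on $N$
$$\widetilde{x}_j^+(z) = g_j(z)^{-1} x_{j,X}^+(z), \qquad \widetilde{x}_j^-(z) = x_{j,X}^-(z).$$
As $\deg(fg) = 0$, the series $\widetilde{\phi}_j^\pm(z)$ have the form required in $\U^{\deg f}$. The $x_{j,X}^\pm(z)$ satisfy \eqref{relphi}, \eqref{relxx} and \eqref{relserre}, as we see by keeping the components indexed by $X$. The modified currents satisfy them too, because all the terms of a given relation are multiplied by the same function. Finally, Step 2 gives
$$g_i^{-1} \sum_{c \in X} D_c(\phi_i) = \sum_{c \in X} D_c(\widetilde{\phi}_i) = \widetilde{\phi}_i^+ - \widetilde{\phi}_i^-.$$
So \eqref{relcom} follows from \eqref{loccom}.

Thus $N$ is an admissible $\U^{\deg f}$-module with $q$--character $F$. Its submodules are stable under $\mathfrak{A}$ and $\mathfrak{H}$, so it is simple by Step 1.
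\end{proof}

\section{Twists of fusion products}

We fix $w \in W$ and
$$f = \prod_{s=1}^p \Psi_{i_s,a_s}^{\varepsilon_s} \qquad (\varepsilon_s = \pm 1), \qquad X = \bigcup_{s=1}^p a_sq^\ZZ.$$
In the first part we attach to $f$ a family of simple $\U$-modules, whose general member is a fusion product and whose special members are finite-dimensional. In the second part we compute the $q$--character of the twist of a general member. The main theorem is deduced in the third part.

\subsection{A family of $\U$-modules}
For $\zeta \in \CC^{\ast}$, let $e_i(\zeta) \in \Tlie$ have entry $\zeta$ at $i$ and $1$ elsewhere. For $\tau = (\tau_s) \in (\CC^{\ast})^p$, set
$$g_{s,\tau} = \big(e_{i_s}(\tau_s)\, \Psi_{i_s,a_s\tau_s^2}^{-1}\big)^{\varepsilon_s}, \qquad g_\tau = \prod_{s=1}^p g_{s,\tau}, \qquad M_\tau = L^-(fg_\tau).$$
The function $\tau_s(1 - a_sz)/(1 - a_s\tau_s^2z)$ takes the values $\tau_s$ at $0$ and $\tau_s^{-1}$ at $\infty$. Hence $M_\tau$ is a $\U$-module. We put $\gamma_\tau = \wt(g_\tau)$, and for $\beta \in Q^+$ we denote by $M_{\tau,\beta}$ the space of weight $\gamma_\tau[\beta]$. We also put
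$$\Xi_\tau = \chi_q(L^-(f)) \prod_{s=1}^p \chi_q(L^-(g_{s,\tau})) \in \Y_e.$$

We say that $\tau$ is \emph{general} if the cosets $a_s\tau_s^2q^\ZZ$ are pairwise distinct and disjoint from $X$. This excludes countably many hypersurfaces. For such $\tau$, Proposition \ref{fusion} gives
\begin{equation}\label{general}
\chi_q(M_\tau) = \Xi_\tau = \chi_q(L^-(f))\, \chi_q(L^-(g_\tau)).
\end{equation}

We say that $\tau$ is \emph{special} if $\tau_s = q_{i_s}^{-\varepsilon_sk_s}$ with $k_s \in \NN$ for all $s$. We have
$$e_i(q_i^k)\, \Psi_{i,a}\Psi_{i,aq_i^{2k}}^{-1} = Y_{i,aq_i}Y_{i,aq_i^3} \cdots Y_{i,aq_i^{2k-1}} \qquad (k \geq 0).$$
So for special $\tau$ the $\ell$-weight $fg_\tau$ is a product of elements $Y_{i,b}^{-1}$. By Theorem \ref{findim}(i), $M_\tau$ is then finite-dimensional of type $1$.

The general points and the special points both form Zariski dense subsets of $(\CC^{\ast})^p$.

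\begin{lem}\label{trace}
For each $\beta \in Q^+$, there is a non-zero Laurent polynomial $d_\beta(\tau)$ with the following property. For every $u \in \U$ of weight zero, $\tau \mapsto \tr(u | M_{\tau,\beta})$ is a regular function on the open set $\{d_\beta \neq 0\}$.
\end{lem}

\begin{proof}
Let $v$ be an $\ell$-lowest weight vector of $M_\tau$. For $u \in \U$, let $\langle u \rangle_\tau$ be the coefficient of $v$ in $uv$. The expansions of $fg_\tau$ at $0$ and at $\infty$ have coefficients in $\CC[\tau_s^{\pm 1}]$. By the triangular decomposition, $\langle u \rangle_\tau$ is therefore a Laurent polynomial in $\tau$.

As $M_\tau$ is simple, $\dim M_{\tau,\beta}$ is the rank of the matrix $(\langle yx \rangle_\tau)$. Here $x$ runs over the words of weight $\beta$ in the $x_{i,r}^+$, and $y$ over the words of weight $-\beta$ in the $x_{i,r}^-$. By \eqref{general}, this rank takes one value $n$ at all general points. So the minors of size $n+1$ vanish identically.

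Choose words $x_1, \dots, x_n$ and $y_1, \dots, y_n$ such that the determinant $d_\beta$ of $\Gamma = (\langle y_kx_l \rangle_\tau)$ is not identically zero. If $d_\beta(\tau) \neq 0$, the $x_lv$ form a basis of $M_{\tau,\beta}$. Then $\tr(u | M_{\tau,\beta}) = \tr(\Gamma^{-1}\Gamma_u)$, where $\Gamma_u = (\langle y_kux_l \rangle_\tau)$.
\end{proof}

\subsection{The $q$--character of the twisted module}

\begin{prop}\label{twist}
Let $\tau$ be general and such that $d_\beta(\tau) \neq 0$ for all $\beta \in Q^+$. Then
$$\chi_q(M_\tau^w) = \Theta_w(\chi_q(M_\tau)).$$
\end{prop}

\noindent Such points $\tau$ exist, since only countably many hypersurfaces are excluded.

\begin{proof}
Let $H$ be a polynomial in the $\phi^+_{i,m}$. For $h \in \M$, let $H(h)$ be its value on the Taylor coefficients of $h$ at $0$. For a series $E = \sum c_h h$ and $\gamma \in \Tlie$, set
$$\langle H, E \rangle_\gamma = \sum_{\wt(h) = \gamma} c_h H(h).$$
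For an admissible module $M$ we have $\langle H, \chi_q(M) \rangle_\gamma = \tr(H | M_\gamma)$. Distinct characters of an algebra are linearly independent. So the numbers $\langle H, E \rangle_\gamma$, for all $H$, determine the component of weight $\gamma$ of $E$.

In the rest of the proof we let $\tau$ vary. The series $\chi_q(L^-(g_{s,\tau}))$ is obtained from a fixed series by the substitution $z \mapsto a_s\tau_s^2z$ and by multiplication by $e_{i_s}(\tau_s)^{\varepsilon_s}$. The ring morphism $\Theta_w$ commutes with this substitution and acts on $\Tlie$ by $w$. It follows that, for fixed $H$ and $\beta$, both
$$\langle H, \Xi_\tau \rangle_{\gamma_\tau[\beta]} \qquad \text{and} \qquad \langle H, \Theta_w(\Xi_\tau) \rangle_{w(\gamma_\tau[\beta])}$$
are Laurent polynomials in $\tau$.

By \eqref{general}, the first one is equal to $\tr(H | M_{\tau,\beta})$ at all general points. By Lemma \ref{trace} and density, the equality holds whenever $d_\beta(\tau) \neq 0$. Hence
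\begin{equation}\label{agree}
\chi_q(M_\tau) \text{ and } \Xi_\tau \text{ agree in weight } \gamma_\tau[\beta] \text{ whenever } d_\beta(\tau) \neq 0.
\end{equation}

Now fix $\beta$, and let $d$ be the product of the $d_{\beta'}$ for $\beta' \in Q^+$ with $\beta - \beta' \in Q^+$. Let $\tau$ be special with $d(\tau) \neq 0$. Then $M_\tau^w \simeq M_\tau$, so Lemma \ref{theta}(iii) gives
$$\chi_q(M_\tau^w) = \chi_q(M_\tau) = \Theta_w(\chi_q(M_\tau)).$$
Since $-Q_w \subset wQ^+$, Lemma \ref{theta}(i) shows that the component of weight $w(\gamma_\tau[\beta])$ of the last series depends only on the components of $\chi_q(M_\tau)$ of weights $\gamma_\tau[\beta']$, with $\beta'$ as above. By \eqref{agree}, we may replace $\chi_q(M_\tau)$ by $\Xi_\tau$ there. We obtain
\begin{equation}\label{traceid}
\tr\big(\mathsf{T}_w^{-1}(H) \,|\, M_{\tau,\beta}\big) = \langle H, \Theta_w(\Xi_\tau) \rangle_{w(\gamma_\tau[\beta])}.
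\end{equation}

The element $\mathsf{T}_w^{-1}(H)$ has weight zero and does not depend on $\tau$. By Lemma \ref{trace}, both sides of \eqref{traceid} are regular on $\{d_\beta \neq 0\}$. The special points with $d \neq 0$ are Zariski dense, so \eqref{traceid} holds on the whole of this open set. For $\tau$ as in the statement, it holds for all $H$ and all $\beta$. This means that $\chi_q(M_\tau^w) = \Theta_w(\Xi_\tau)$, and we conclude by \eqref{general}.
\end{proof}

\subsection{Simplicity of the twisted factor}

\begin{thm}\label{main}
Let $w \in W$.
\begin{enumerate}
\item[(i)] For every $f \in \M$, the series $\Theta_w(\chi_q(L^-(f)))$ is the $q$--character of a simple admissible $\U^{w \deg f}$-module.
\item[(ii)] For every simple finite-dimensional $\U^\mu$-module $N$, the series $\Theta_w(\chi_q(N))$ is the $q$--character of a simple $\U^{w\mu}$-module in the category $\mathcal{O}$.
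\end{enumerate}
\end{thm}

\begin{proof}
Multiplying $f$ by $\gamma \in \Tlie$ multiplies the series by $w\gamma$. So we can assume that $f$ has the form fixed at the beginning of this section. Choose $\tau$ as in Proposition \ref{twist}. The $\U$-module $M_\tau^w$ is simple and admissible, and by \eqref{general}
$$\chi_q(M_\tau^w) = FG, \qquad F = \Theta_w(\chi_q(L^-(f))), \qquad G = \Theta_w(\chi_q(L^-(g_\tau))).$$
Here $f$ is supported on $X$ and $g_\tau$ on $X'$. By Lemmas \ref{support} and \ref{theta}(ii), the terms of $F$ lie in $T_w(f)\A_X$ and those of $G$ in $T_w(g_\tau)\A_{X'}$. Moreover $T_w(f)$ is supported on $X$ and $T_w(g_\tau)$ on $X'$.

By Lemma \ref{theta}(i) and the inclusion $-Q_w \subset wQ^+$, the component of $F$ of weight $w(\wt f)$ is exactly $T_w(f)$. Likewise $T_w(g_\tau)$ has coefficient $1$ in $G$. So Proposition \ref{extract} applies and proves (i).

For (ii), write $N = L^-(f)$. As $\chi_q(N)$ is a finite sum, Lemma \ref{theta}(i) shows that the weights of $F$ lie in finitely many cones $\gamma[-Q^+]$.
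\end{proof}

\begin{rem}
Since $\Theta_w$ is a ring morphism, Theorem \ref{main}(ii) also transports simple fusion products of finite-dimensional modules to simple fusion products. For the longest element of $W$, it should be compared with the duality between the categories $\mathcal{O}^+$ and $\mathcal{O}^-$ of the Borel algebra \cite{HL, P}.
\end{rem}

\section{Application to extended $QQ$-systems}

The first part of this section recalls the $Q$-variables and the relations which characterize them. In the second part we prove the conjecture of Frenkel and Hernandez and list its consequences.

\subsection{Reminder about $Q$-variables}
Following \cite{FH4}, set
$$\Psi_{w\omega_i,a} = T_w(\Psi_{i,a}), \qquad \Q_{w\omega_i,a} = \Theta_w(\Psi_{i,a}).$$
These elements depend only on $w\omega_i$ and $a$. (For the series $\Q_{w\omega_i,a}$ this also results from Theorem \ref{thmQ}, whose proof works for any reduced expression.) If $\ell(ws_i) > \ell(w)$, they satisfy the extended $QQ$-system
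\begin{multline}\label{QQ}
\Q_{ws_i\omega_i,aq_i}\, \Q_{w\omega_i,aq_i^{-1}} - [-w\alpha_i]\, \Q_{ws_i\omega_i,aq_i^{-1}}\, \Q_{w\omega_i,aq_i} \\
= \prod_{j \neq i} \prod_{s=0}^{-C_{ij}-1} \Q_{w\omega_j,aq_i^{C_{ij}+1+2s}}.
\end{multline}

We recall the verification, which fixes our normalization. By \eqref{defA},
\begin{align*}
\Theta_i(\Psi_{i,aq_i})\, \Psi_{i,aq_i^{-1}} &= \Pi_{i,a}\, \Sigma_{i,aq_i^{-1}},\\
[-\alpha_i]\, \Theta_i(\Psi_{i,aq_i^{-1}})\, \Psi_{i,aq_i} &= \Pi_{i,a}\, A_{i,aq_i^{-1}}^{-1}\, \Sigma_{i,aq_i^{-3}}.
\end{align*}
The difference of these two series is $\Pi_{i,a}$, which is \eqref{QQ} for $w = e$. The general case follows by applying $\Theta_w : \Y_{s_i} \to \Y_{ws_i}$.

Conversely, since $w\alpha_i > 0$, relation \eqref{QQ} determines the $\Q_{ws_i\omega_i,a}$ from the $\Q_{w\omega_j,b}$, weight by weight. So the $Q$-variables are the unique solution of \eqref{QQ}, in series with weights bounded above, such that $\Q_{\omega_i,a} = \Psi_{i,a}$.

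\subsection{$Q$-variables as simple modules}

\begin{thm}\label{thmQ}
Let $\Glie$ be any simple Lie algebra and let $w \in W$. For all $i_1, \dots, i_p \in I$ and $a_1, \dots, a_p \in \CC^{\ast}$,
$$\chi_q\Big(L\Big(\prod_{s=1}^p \Psi_{w\omega_{i_s},a_s}\Big)\Big) = \prod_{s=1}^p \Q_{w\omega_{i_s},a_s}.$$
\end{thm}

\noindent The case $p = 1$ is the conjecture stated in the introduction.

\begin{proof}
The $\ell$-weight $f = \prod_s \Psi_{i_s,a_s}$ is polynomial, so $\chi_q(L^-(f)) = f$. By Theorem \ref{main}, the product $\Theta_w(f) = \prod_s \Q_{w\omega_{i_s},a_s}$ is the $q$--character of a simple module. By Lemma \ref{theta}(i), all its terms other than $T_w(f)$ have weights in $[-Q^+ \setminus \{0\}]$. So this module has $\ell$-highest weight $T_w(f)$.
\end{proof}

The Grothendieck ring of the category $\mathcal{O}$, summed over all shifts, embeds into the ring of series by $\chi_q$ \cite{H}. We write $L_{w\omega_i,a}$ for $L(\Psi_{w\omega_i,a})$. The ordinary character $\ch$ is obtained from the $q$--character by applying $\wt$ to each term.

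\begin{cor}\label{cor}
For every $\Glie$ and every $w \in W$, the following statements hold.
\begin{enumerate}
\item[(i)] The coefficients of $\Q_{w\omega_i,a}$ are non-negative, and the classes $[L_{w\omega_i,a}]$ satisfy the extended $QQ$-system \eqref{QQ}.
\item[(ii)] Any monomial in the $[L_{w\omega_i,a}]$ $(i \in I$, $a \in \CC^{\ast})$ is the class of a simple module. In particular these modules are real.
\item[(iii)] Let $V$ be a finite-dimensional $\U$-module of type $1$. In $\chi_q(V)$, replace each $Y_{i,a}$ by
$$[w\omega_i]\, \frac{[L_{w\omega_i,aq_i^{-1}}]}{[L_{w\omega_i,aq_i}]}.$$
The result is equal to $[V]$ (extended Baxter relation).
\item[(iv)] We have
$$\ch(L_{w\omega_i,a}) = \prod_{\beta > 0,\ \beta(w\omega_i^\vee) < 0} \big(1 - [-\beta]\big)^{\beta(w\omega_i^\vee)}.$$
\end{enumerate}
\end{cor}

\begin{proof}
Points (i) and (ii) follow at once from Theorem \ref{thmQ} and \eqref{QQ}. The substitution in (iii) is $\Theta_w$, so this point follows from Lemma \ref{theta}(iii).

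For (iv), note that $\ch(\Sigma_{j,a}) = (1 - [-\alpha_j])^{-1}$. Hence, if all the terms of a series $E$ have degree $\nu$,
$$\ch(\Theta_j(E)) = s_j(\ch(E))\, (1 - [-\alpha_j])^{-\alpha_j(\nu)}.$$
By induction on $\ell(w)$ we obtain $\ch(\Q_{w\omega_i,a}) = \prod_{\beta \in \Delta_w} (1 - [-\beta])^{\beta(w\omega_i^\vee)}$. The exponents are non-positive, and every positive root $\beta$ with $\beta(w\omega_i^\vee) < 0$ belongs to $\Delta_w$.
\end{proof}

\begin{rem}
When $w$ is the longest element, the $L_{w\omega_i,a}$ are the negative prefundamental modules. In this case (iv) recovers the character formula conjectured in \cite{MY} and proved in general in \cite{N}.

This formula also makes the link with \cite{Ma} precise. Let $f$ be polynomial of degree $\mu$. The two factors in the proof of Theorem \ref{main} then have characters, up to an element of $\Tlie$,
$$\ch(F) = \prod_{\beta > 0,\ w\beta < 0} (1 - [w\beta])^{-\beta(\mu)}, \qquad \ch(G) = \prod_{\beta > 0,\ w\beta > 0} (1 - [w\beta])^{-\beta(\mu)}.$$
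So the two factors of $M_\tau^w$ are an $\ell$-highest weight module and an $\ell$-lowest weight module.
\end{rem}

\begin{rem}
Theorem \ref{thmQ} deals with monomials in the $Q$-variables attached to one element $w$. The conjecture of \cite{GHL1, GHL2} that all cluster monomials are classes of real simple modules is stronger, and it is not proved here.
\end{rem}

\end{document}
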